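\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shX}{\mathcal{X}}
\newcommand{\shY}{\mathcal{Y}}
\newcommand{\foV}{\mathfrak{V}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\Aff}{\mathcal{A}\mathit{ff}}
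\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Cay}{\operatorname{Cay}}

\begin{document}

\begin{abstract}
We prove Morrison's conjecture, that mirror symmetry reverses conifold transitions, for the nodal Calabi--Yau threefolds attached to tropical conifolds. Every tropical conifold gives such a threefold. It is smoothable if and only if its mirror has a projective small resolution, and every such resolution forms a Gross--Siebert mirror pair with the smoothing. Both conditions are equivalent to the existence of a tropical $2$-cycle through all nodes. We show that such a cycle yields a tropical resolution, as conjectured by Casta\~no-Bernard and Matessi.
\end{abstract}

\title[Tropical conifolds and the reversal of conifold transitions]{Tropical conifolds and the reversal of conifold transitions by mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

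\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A conifold transition passes from a small resolution of a nodal Calabi--Yau threefold to a smoothing of it. Morrison \cite{Mo} conjectured that the mirrors of the two ends are again related by a conifold transition, with resolution and smoothing exchanged. We prove this in the setting of the Gross--Siebert program. The mechanism is already visible at a single node.

\subsection{One node as a guiding example}
Consider the family of hypersurfaces in $\CC^2\times(\CC^*)^2$ given by
$$xy=t\,(1+z_1+z_2+rz_1z_2).$$
For $r=1$ the right hand side factors and the fibers with $t\neq0$ have a node. The discriminant of the associated affine manifold has a four-valent vertex, dual to the Newton square of the right hand side. For $r=t$ we obtain a degeneration of smooth threefolds. The exponents $0,0,0,1$ of $r$ cut the square along a diagonal, and the four-valent vertex splits into two trivalent ones. The mirror is modeled on the toric variety of the cone over the square, and the same diagonal resolves its node.

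So one number, the exponent of $r$, smooths one side and resolves the other. On a compact threefold the exponents at different nodes are not independent. We have to find the permitted exponents and realize them, first tropically and then by projective varieties.

\subsection{Tropical conifolds and nodal threefolds}
Let $\bB=(B,\sP,\varphi)$ be a positive polarized tropical manifold in the sense of \cite{GS06,GS11}, with $B$ a closed connected oriented $3$-manifold. Thus $\sP$ is a decomposition into lattice polytopes without self-intersections and with compatible fan structures, and $\varphi$ is a strictly convex integral multivalued piecewise linear function. Let $\Delta$ be the discriminant, $\iota\colon B\setminus\Delta\to B$ the inclusion, and $\Lambda,\check\Lambda$ the local systems of integral tangent and cotangent vectors. The monodromy near a two-cell $\rho$ or an edge $\omega$ is recorded by a lattice polytope $P_\rho$ or $\check P_\omega$, see \S\ref{sec-weights}. The following notion is due to Casta\~no-Bernard and Matessi \cite{CBM}.

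\begin{definition}
We call $\bB$ a {\bf tropical conifold} if each $P_\rho$ and each $\check P_\omega$ is a point, a unit segment, a standard triangle or a unit square. The squares give the four-valent vertices of $\Delta$, called {\bf nodes}. A node is \emph{negative} if it comes from some $P_\rho$ and \emph{positive} if it comes from some $\check P_\omega$. We write $N$ for the set of nodes and call $\bB$ {\bf smooth} if $N=\emptyset$.
\end{definition}

The discrete Legendre transform $\check\bB$ is again a tropical conifold. It has the same underlying pair $(B,\Delta)$, with $\Lambda$ and $\check\Lambda$ exchanged. We assume that $B$ is a rational homology sphere. This is automatic when there is a node, see Proposition~\ref{prop-b1}.

A \emph{degeneration of type $\bB$} is a projective toric degeneration over $\CC[[t]]$ with intersection complex $\bB$, trivial gluing data and the standard local models, see Definition~\ref{def-type}. Its geometric generic fiber is a \emph{threefold of type $\bB$}. For smooth $\bB$, Gross and Siebert \cite{GS11} constructed such degenerations. Threefolds of types $\bB$ and $\check\bB$ are then smooth and form a \emph{Gross--Siebert mirror pair}. The following extension was anticipated in \cite[\S1.4]{CBM}.

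\begin{theorem}\label{thm-exist}
Every tropical conifold $\bB$ admits a degeneration of type $\bB$. A threefold of type $\bB$ is Calabi--Yau, and its singularities are ordinary double points, one for each node of $\bB$.
\end{theorem}

\subsection{Good relations and Morrison's conjecture}
A {\bf tropical smoothing} of $\bB$ is a smooth $\bB'=(B',\sP',\varphi')$ such that $\sP'$ subdivides a dilate of $\sP$ and the affine structure of $B'$ arises from that of $B$ by moving $\Delta$ inside the two-skeleton of $\sP$. Away from the nodes the move is an isotopy. A negative node splits into two trivalent vertices, and the two lines that cross at a positive node are pulled apart along the edge. The Legendre transform $\check\bB'$ is then called a {\bf tropical resolution} of $\check\bB$.

Let $B^\circ$ be the complement of small open balls around the nodes, and $S_p$ the sphere around $p\in N$. A {\bf tropical $2$-cycle} in $\check\bB$ is a class in $H_2(B^\circ,\partial B^\circ;\iota_*\check\Lambda_\QQ)$, in the homology theory of \cite{Ru21}. Its \emph{multiplicity} at $p$ is its boundary in $H_1(S_p,\iota_*\check\Lambda_\QQ)\cong\QQ$. Let $X_{\check B}\to B$ be the topological conifold of \cite{CBM} that compactifies the cotangent torus bundle of $\check\bB$. A linear relation is called \emph{good} if none of its coefficients is zero.

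\begin{theorem}\label{thm-equiv}
Let $Y$ and $\check Y$ be threefolds of types $\bB$ and $\check\bB$. The following are equivalent.
\begin{enumerate}
\item Some tropical $2$-cycle in $\check\bB$ has non-zero multiplicity at every node.
\item The vanishing cycles of $X_{\check B}$ satisfy a good relation.
\item $\bB$ has a tropical smoothing, that is, $\check\bB$ has a tropical resolution.
\item $Y$ is smoothable.
\item $\check Y$ has a projective small resolution.
\end{enumerate}
\end{theorem}

Our main result identifies the two smooth threefolds.

\begin{theorem}\label{thm-main}
Let $Y$ and $\check Y$ be threefolds of types $\bB$ and $\check\bB$, and let $\check Y'\to\check Y$ be any projective small resolution. There is a tropical smoothing $\bB'$ of $\bB$ such that $\check Y'$ is a threefold of type $\check\bB'$ and every smoothing of $Y$ is deformation equivalent to a threefold of type $\bB'$.
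\end{theorem}

Apply the two theorems to both $\bB$ and $\check\bB$. We find that $Y$ is the middle of a projective conifold transition if and only if $\check Y$ is. In that case the smoothing of either one is mirror to each projective small resolution of the other. This is Morrison's conjecture for these threefolds. We make no claim about other extremal transitions.

\subsection{Earlier work}
Morrison observed that nested reflexive polytopes give reversed transitions of toric hypersurfaces. Toric complete intersections were studied in \cite{Ma,Fre} and local Calabi--Yau manifolds in \cite{KL}. In \cite{BCKS,BK}, the conjecture serves as a recipe for constructing mirrors. Good relations are the criterion of Friedman and Tian for complex smoothings \cite{Fr,Ti}, and that of Smith, Thomas and Yau for symplectic resolutions \cite{STY}.

The closest work is \cite{CBM}, which builds on the local models of \cite{Gr01b}. It introduces certain embedded tropical $2$-cycles and shows that they produce good relations on both sides of the mirror. It conjectures that all good relations come from tropical cycles, and that these cycles make the tropical conifold resolvable and its mirror smoothable. The latter is proved there for special configurations of nodes. The implication (2)$\Rightarrow$(3) of Theorem~\ref{thm-equiv} proves it in general. Proposition~\ref{prop-vanishing} proves the former with cycles understood as homology classes. We do not study whether every class is a combination of embedded cycles.

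For boundaries of four-dimensional reflexive polytopes, Prince \cite{Pr} obtained simple affine manifolds by extending consistent slopes on edges to convex functions on cells. Construction~\ref{con-refine} is of the same kind. Here $B$ is arbitrary and the slopes come from a cohomology class.

\subsection{The method}
A tropical $2$-cycle is dual to a class in $H^1(B\setminus N,\iota_*\check\Lambda_\QQ)$. We represent this class by a multivalued function that is convex on each cell. The resulting subdivision is a Mumford degeneration of the central fiber on one side and a birational modification on the other. The main difficulty is to smooth the whole Mumford degeneration at once, including the fiber that carries the nodes. We do this by showing that obstructions are detected on single fibers, where they vanish by Felten's logarithmic Bogomolov--Tian--Todorov theorem \cite{Fe}. Ruddat's perfect pairing \cite{Ru21} then shows that the two constructions account for all transitions.

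\section{The weights of a cohomology class at the nodes}\label{sec-weights}
In this section we attach to a cohomology class one number for each node, and we compare the numbers that occur for $\bB$ and $\check\bB$.

We write $v,\omega,\rho,\sigma$ for cells of dimension $0,1,2,3$, and $\tau$ for any cell. Let $\rho$ separate $\sigma$ from $\sigma^+$, and let $n_\rho$ be the primitive integral affine function that vanishes on $\rho$ and is positive on $\sigma^+$. Parallel transport through a vertex $v\in\rho$ gives $T_v\colon\Lambda_{\sigma^+}\to\Lambda_\sigma$. There are $m_v\in\Lambda_\rho$, unique up to a common translation, with
\begin{equation}\label{eq-monodromy}
T_{\bar v}-T_v=\langle n_\rho,\cdot\,\rangle\,(m_{\bar v}-m_v).
\end{equation}
Their convex hull is $P_\rho$. If $\omega=[v,\bar v]$ is an edge of $\rho$ with primitive vector $d_\omega$ pointing to $\bar v$, then $m_{\bar v}-m_v$ is $0$ or $d_\omega$. In the second case we call $\rho$ a {\bf leg} at $\omega$. Oriented cyclically around $\omega$, the normals $n_\rho$ of the legs are the edge vectors of $\check P_\omega$.

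If there are two or three legs at $\omega$, we say they form one {\bf branch}. At a positive node there are two branches, each a pair of opposite legs. In every case, the linear relations among the normals of the legs are generated by
\begin{equation}\label{eq-balance}
\sum_{\rho\in I}n_\rho=0\qquad\text{for each branch }I.
\end{equation}

\begin{lemma}\label{lem-link}
For each node $p$, the space $H^1(S_p,\iota_*\check\Lambda_\QQ)$ has dimension one.
\end{lemma}
\begin{proof}
The sheaf has rank three, except at four points where it has rank two, so its Euler characteristic is $2$. The groups $H^0$ and $H^2$ are the invariants and coinvariants of the monodromy. By \eqref{eq-monodromy} their dimensions are $1$ and $2$ in some order.
\end{proof}

Let $\Aff$ be the sheaf of rational affine functions on $B$. There is an exact sequence
$$0\to\QQ\to\Aff\to\iota_*\check\Lambda_\QQ\to0,$$
which near a node $p$ is split by the functions vanishing at $p$. Fix $s\in H^1(B\setminus N,\iota_*\check\Lambda_\QQ)$. Its image in $H^2(B\setminus N,\QQ)$ vanishes on each $S_p$, and hence vanishes because $H^2(B,\QQ)=0$. So $s$ lifts to an $\Aff$-torsor $\shA$ on $B\setminus N$. Let $\shA_\sigma$ be its set of sections over the interior of $\sigma$, and let $C_v\colon\shA_\sigma\to\shA_{\sigma^+}$ be continuation through $v$.

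\begin{lemma}\label{lem-heights}
For $e\in\shA_\sigma$ and $\rho\subset\sigma$ there is a function $\lambda_e$ on the vertices of $P_\rho$, unique up to a constant, with
\begin{equation}\label{eq-heights}
C_{\bar v}e-C_ve=-\big(\lambda_e(m_{\bar v})-\lambda_e(m_v)\big)\,n_\rho .
\end{equation}
For an affine function $\ell$ we have $\lambda_{e+\ell}=\lambda_e-d\ell$.
\end{lemma}
\begin{proof}
Let $\omega=[v,\bar v]$ be an edge of $\rho$. Take a section $e_0$ of $\shA$ near the midpoint of the segment that joins the barycenters of $\omega$ and $\rho$. Then $C_ve_0=C_{\bar v}e_0$. For $e=e_0+\ell$, formula \eqref{eq-monodromy} gives $C_{\bar v}e-C_ve=\langle d\ell,m_{\bar v}-m_v\rangle n_\rho$. This is a multiple of $n_\rho$, and it is zero if $m_v=m_{\bar v}$. The vertices with a given value of $m_v$ are consecutive in $\partial\rho$, so the assertions follow.
\end{proof}

For $\tau\subset\sigma$, let $\shA_\tau$ be $\shA_\sigma$ modulo the affine functions that vanish on $\tau$. By \eqref{eq-heights}, continuation through a vertex of $\tau$ identifies these sets for different $\sigma$, independently of the vertex. The function $\lambda_e$ only depends on $e\in\shA_\rho$. For $\omega=[v,\bar v]\subset\rho$, the \emph{slope}
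$$b_\rho(e)=\lambda_e(m_{\bar v})-\lambda_e(m_v)$$
only depends on $e\in\shA_\omega$. Continuing $e$ once around $\omega$ gives back $e$, whether we pass through $v$ or through $\bar v$. Hence $\sum_\rho b_\rho(e)n_\rho=0$. By \eqref{eq-balance}, all legs in a branch $I_i$ have the same slope $b_i(e)$.

We define the {\bf weight} of $s$ at a node by
$$a_p=\lambda_e(m_{00})-\lambda_e(m_{10})-\lambda_e(m_{01})+\lambda_e(m_{11})\qquad\text{or}\qquad a_p=b_1(e)-b_2(e),$$
according as $p$ is negative or positive. Here the corners $m_{ij}$ of the square and the two branches are labeled once and for all. The weight does not depend on $e$.

\begin{lemma}\label{lem-weight}
The weight is induced by an isomorphism $H^1(S_p,\iota_*\check\Lambda_\QQ)\to\QQ$.
\end{lemma}
\begin{proof}
The map $C_v$ is also continuation through any point of the component of $\rho\setminus\Delta$ containing $v$. So $a_p$ is a linear function on $H^1(S_p,\Aff)=H^1(S_p,\iota_*\check\Lambda_\QQ)$. If $a_p=0$, we can change $e$ by an affine function so that $\lambda_e$ is constant, respectively $b_1(e)=b_2(e)=0$. By \eqref{eq-heights}, $e$ then continues to a section of $\shA$ on a punctured neighborhood of $p$. So the function is injective, and we conclude by Lemma~\ref{lem-link}.
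\end{proof}

Let $\sfS\subset\QQ^N$ be the space of weight vectors $(a_p)$ of all classes $s$, and $\check\sfS$ the corresponding space for $\check\bB$. By Poincar\'e--Lefschetz duality \cite[Theorem~1 and Appendix~B]{Ru21}, $\sfS$ is also the space of multiplicities of the tropical $2$-cycles in $\check\bB$.

\begin{proposition}\label{prop-dual}
We have $\dim\sfS+\dim\check\sfS=|N|$.
\end{proposition}
\begin{proof}
By \cite[Theorem~3]{Ru21}, the cap product pairing between $H_1(\,\cdot\,,\iota_*\Lambda_\QQ)$ and $H^1(\,\cdot\,,\iota_*\check\Lambda_\QQ)$ is perfect on an affine manifold with simple singularities, possibly with boundary. Apply this to $B^\circ$ and to a collar of $\partial B^\circ$. It follows that the annihilator of $\sfS\subset H^1(\partial B^\circ,\iota_*\check\Lambda_\QQ)$ is the kernel of
$$H_1(\partial B^\circ,\iota_*\Lambda_\QQ)\to H_1(B^\circ,\iota_*\Lambda_\QQ).$$
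This kernel is the image of $H_2(B^\circ,\partial B^\circ;\iota_*\Lambda_\QQ)$, which is $\check\sfS$.
\end{proof}

\begin{proposition}\label{prop-vanishing}
After rescaling the coordinates of $\QQ^N$, the space of linear relations among the vanishing cycles of $X_{\check B}$ equals $\sfS$.
\end{proposition}
\begin{proof}
We use the following properties of $f\colon X_{\check B}\to B$ from \cite{Gr01a,Gr01b,CBM}. The fibers have dimension three, and there is a section that misses the singular points. Over $B\setminus N$ we have $R^jf_*\QQ=\iota_*\bigwedge^j\check\Lambda_\QQ$. Over a ball $D_p$ around a node, $f$ is modeled on an open subset of $\{xy=zw\}$, and the plane $\{x=z=0\}$ misses some smooth fiber.

Let $X^*$ be the complement of the singular points. By Lefschetz duality, the space of relations is the image of $H^2(X^*,\QQ)$ in the second cohomology of the links $S^2\times S^3$. The plane gives a class $\gamma_p\in H^2(X^*\cap f^{-1}D_p,\QQ)$ that is non-zero on the link and zero on smooth fibers. Restriction from $X^*\cap f^{-1}D_p$ to $f^{-1}(D_p\setminus p)$ is injective on $H^2$, because we remove a set of codimension three. By the Leray spectral sequence, the classes on $f^{-1}(D_p\setminus p)$ that vanish on the smooth fibers and on the section form the line $H^1(S_p,\iota_*\check\Lambda_\QQ)$. So $\gamma_p$ spans this line.

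Next, $H^0(B\setminus N,R^2f_*\QQ)=H^0(B,\iota_*\Lambda_\QQ)=0$. Indeed, as $H^1(B,\QQ)=0$, a section is the differential of a global affine function on $\check\bB$. Such a function has a maximum at a vertex and is therefore constant. Hence a class on $X^*$ has a Leray component $s\in H^1(B\setminus N,\iota_*\check\Lambda_\QQ)$, and over $D_p$ it equals $a_p\gamma_p$ up to a fixed non-zero factor. Conversely, every $s$ lifts to a class on $f^{-1}(B\setminus N)$ that vanishes on the section. Over $D_p\setminus p$ this class is a multiple of $\gamma_p$, so it extends to $X^*$ by Mayer--Vietoris.
\end{proof}

\section{Tropical smoothings from convex functions}\label{sec-refine}
Here we prove the combinatorial part of Theorem~\ref{thm-equiv}.

\begin{theorem}\label{thm-tropical}
The tropical conifold $\bB$ has a tropical smoothing if and only if $\sfS$ contains a vector without zero entries.
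\end{theorem}

We will later need the construction for classes with some vanishing weights as well.

\begin{construction}\label{con-refine}
Let $s\in H^1(B\setminus N,\iota_*\check\Lambda_\QQ)$ be arbitrary, with torsor $\shA$. For $e\in\shA_\rho$ set $\tilde m=(m,\lambda_e(m))$ and
$$\tilde P_\rho=\conv\{\tilde m\mid m\text{ a vertex of }P_\rho\}+\RR_{\ge0}\cdot(0,1).$$

\emph{Step 1: convex functions on the cells.} We construct convex rational piecewise affine functions $\psi_e\colon\tau\to\RR$ for $e\in\shA_\tau$. They will be compatible with restriction to faces, satisfy $\psi_{e+\ell}=\psi_e-\ell$, and have the following property for some $\delta>0$:
\begin{equation}\label{eq-summand}
\delta\tilde P_\rho\text{ is a Minkowski summand of the epigraph of }\psi_e\text{ over }\rho.
\end{equation}
On each cell it suffices to treat one $e$. Choose the values at the vertices arbitrarily. On an edge, take a convex function with the given end values that has each $b_i(e)$ as its slope on some segment. This is possible, since we may keep these segments short and add a steep segment at each end. Let $\delta$ be rational and less than the lengths of all these segments.

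On a two-cell write $\rho=\rho_0+\delta P_\rho$, where $\rho_0$ has the same normal fan as $\rho$. The graph of $\psi_e$ over $\partial\rho$ is a closed polygonal path. Over each edge at which $\rho$ is a leg, shorten the segment of slope $b_\rho(e)$ by $\delta$. The removed vectors are the steps $\delta(\tilde m_{\bar v}-\tilde m_v)$ of a closed path. So what remains is again closed. It is the graph of a function on $\partial\rho_0$ that is convex on each edge. Let $G$ be the convex hull of its epigraph. Faces of a Minkowski sum are sums of faces, so $G+\delta\tilde P_\rho$ is, up to a vertical shift, the epigraph of a convex function on $\rho$ with the given boundary values. This defines $\psi_e$ on $\rho$. On a three-cell take the convex envelope of the boundary values.

Let $\sP'$ be the subdivision into domains of linearity. We dilate $B$, keeping all slopes, until its vertices are integral. By \eqref{eq-summand}, the graph of $\psi_e$ over a cell $\tau'\subset\rho$ has a dilate of a face of $\tilde P_\rho$ as a summand. Let $P_{\tau'}\subset P_\rho$ be the projection of this face. For a vertex $v'$ it is a vertex $m_{v'}$ of $P_\rho$, which is the old one if $v'\in\sP$. For an edge $[v',\bar v']\subset\rho$,
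\begin{equation}\label{eq-parallel}
\tilde m_{\bar v'}-\tilde m_{v'}\ \in\ \RR_{\ge0}\cdot\big(\bar v'-v',\ \psi_e(\bar v')-\psi_e(v')\big).
\end{equation}
Along an edge of $\sP$ at which $\rho$ is a leg, $m_{v'}$ jumps exactly at the segment of slope $b_\rho(e)$.

\emph{Step 2: the affine structure.} At a vertex $v'$ of $\sP'$, glue the tangent wedges across each $\rho\ni v'$ by $T_v$, where $v$ is a vertex of $\rho$ with $m_v=m_{v'}$. Glue the sets $\shA_\sigma$ by the corresponding $C_v$. Consistency only needs checking when $v'$ is interior to an edge $\omega$ of $\sP$. There the gluings differ from those at an endpoint of $\omega$ for the legs whose segment lies in between. These legs form a union of branches, and the slope is constant on each branch. By \eqref{eq-monodromy}, \eqref{eq-balance} and \eqref{eq-heights}, both compositions around $\omega$ are still the identity.

By \eqref{eq-parallel}, the gluings at the two ends of an edge of $\sP'$ differ by shears along that edge. So the fan structures are compatible and define a positive tropical manifold $(B',\sP')$. Its monodromy polytopes are points, except in the following cases.
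\begin{itemize}
\item A two-cell $\rho'\subset\rho$ has the polytope $P_{\rho'}$. This is a cell of the subdivision of $P_\rho$ induced by $\lambda_e$.
\item An edge $\omega'$ that meets the interior of $\rho$, with $P_{\omega'}$ a segment, has the polytope $[0,n_\rho]$.
\item An edge $\omega'\subset\omega$ inherits those branches $I_i$ for which $b_i(e)$ is the slope of $\psi_e$ on $\omega'$.
\end{itemize}
A square therefore survives exactly when $a_p=0$.

\emph{Step 3: the polarization.} At $v'$, choose sections $e\in\shA_\sigma$ that correspond under the gluings. The $\psi_e$ patch to a piecewise affine function near $v'$, well defined up to an affine function. Given an edge $[v',\bar v']$, choose $e$ so that $\psi_e$ is constant on it. By \eqref{eq-parallel}, $\lambda_e(m_{v'})=\lambda_e(m_{\bar v'})$ for every $\rho$ containing the edge. By \eqref{eq-heights}, the same sections then correspond under the gluings at $\bar v'$. So we obtain a multivalued function $\psi$ on $B'$. It becomes integral after multiplying $s$ by a positive integer.

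The function $\varphi$ is also defined on $B'$, since the quotient fans along the cells of $\sP$ have not changed. Its kinks are positive on the two-skeleton of $\sP$ and zero elsewhere, while those of $\psi$ are positive elsewhere. We add a large multiple of $\varphi$ to $\psi$ to make $\psi$ strictly convex. This does not change its graph over a cell of $\sP$, up to a shear. Finally we set $\bB'=(B',\sP',\psi+\varphi)$. It is a tropical conifold whose nodes are the $p$ with $a_p=0$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm-tropical}]
Apply the construction to a class with all $a_p\neq0$. The new discriminant lies in the two-skeleton of $\sP$. Inside $\rho$ it is dual to the edges $\omega'$ for which $P_{\omega'}$ is a segment. By \eqref{eq-summand} it is thus isotopic to the tropical curve with Newton polytope $P_\rho$ and coefficients $\lambda_e$. The complementary region labeled $m_v$ is glued by $T_v$, as in $B$. The legs of one branch meet the edge $\omega$ in a common point, and different branches meet it in different points. So $\bB'$ is a tropical smoothing.

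Conversely, let $(B',\sP',\varphi')$ be a tropical smoothing. The local representatives of $\varphi'$ form a torsor under affine functions. The isotopy transports it to $B\setminus N$ without changing $\shA_\sigma$ and $C_v$. Let $\omega'\subset\rho$ be an edge that meets the discriminant. A representative of $\varphi'$ that vanishes on $\omega'$ is single-valued near $\omega'$. By \eqref{eq-heights}, the segment joining the points $\tilde m$ at the two ends of $\omega'$ is therefore parallel to the graph of $\varphi'$ over $\omega'$.

At a negative node it follows that the two lifted triangles are parallel to the graph of $\varphi'$ over two different two-cells in $\rho$. At a positive node, $b_1$ and $b_2$ are the slopes of $\varphi'$ on two different edges in $\omega$. In both cases strict convexity gives $a_p\neq0$.
\end{proof}

\section{A family of central fibers and its local models}\label{sec-charts}
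We now globalize the two-parameter family of the introduction. We start from the output of Construction~\ref{con-refine}, or from the \emph{trivial refinement} $\sP'=\sP$, $\psi=0$, $\lambda=0$. In the trivial case everything below is constant in $r$.

For $\tau\in\sP$, the epigraph of $\psi$ over $\tau$ is a lattice polyhedron, defined up to an integral shear. Let $X_\tau$ be its toric variety. The vertical direction gives a projective morphism $r\colon X_\tau\to\bA^1$. Gluing the $X_\tau$ along the inclusions of faces gives a scheme $X$, flat and projective over $\bA^1$. We write $X(c)$ for the fiber over $c$. Then $X(1)$ is the union $X_0(\bB)$ of the toric varieties of the cells of $\sP$, and $X(0)=X_0(\bB')$.

For a vertex $v\in\rho$ of $\sP'$, we define the \emph{slab function}
$$f_{\rho,v}=\sum_{m\text{ a vertex of }P_\rho}z^{\tilde m-\tilde m_v}$$
on the affine chart of $X_\rho$ at $v$. These functions cut out a nef Cartier divisor $Z_\rho\subset X_\rho$ that contains no toric stratum. Set $Z=\bigcup Z_\rho$. Let $k_\rho$ be the kink of $\varphi$ along $\rho$. We look for deformations of $X$ which at the generic point of $X_\rho$ are given by
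\begin{equation}\label{eq-slab}
z^{\tilde u}\,z^{-\tilde T_v\tilde u}=t^{k_\rho}f_{\rho,v}.
\end{equation}
Here $\tilde u=(u,\alpha)$ is tangent to the epigraph over $\sigma^+$, with $\langle n_\rho,u\rangle=1$, and $\tilde T_v$ is the lift of $T_v$ given by a representative of $\psi$ at $v$. By Step~3 of the construction, \eqref{eq-monodromy} holds with tildes. So \eqref{eq-slab} is independent of $v$.

At an edge $\omega\in\sP$, the $f_{\rho,v}$ in a branch $I_i$ have the same restriction $f_i=1+z^{\pm(d_\omega,b_i)}$ to $X_\omega$. All other slab functions restrict to $1$. For a positive node $p$, let $\Gamma_p\subset X_\omega$ be given by $f_1=f_2=0$. For a negative node, let $\Gamma_p\subset X_\rho$ be given by $f_{\rho,v}$ and its logarithmic derivatives over $\bA^1$. On this subscheme the four monomials of $f_{\rho,v}$ agree up to sign, so they are invertible. We may therefore write the slab function as $1+z_1+z_2+r^{|a_p|}z_1z_2$, and then $z_1=z_2=-1$ on $\Gamma_p$. In both cases
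$$\Gamma_p\cong\Spec\CC[r]/(r^{|a_p|}-1).$$
If $P_\rho$ is a simplex, then $f_{\rho,v}$ and its logarithmic derivatives have no common zero.

Let $R$ be the localization of $\CC[r]$ at the polynomials $(r^{|a_p|}-1)/(r-1)$ with $a_p\neq0$. From now on we restrict $X$ to $\Spec R$. Then $\Gamma_p$ is a point over $r=1$ if $a_p\neq0$, and a section otherwise. Set $\Gamma=\bigcup\Gamma_p$.

The following local models are adapted from \cite[\S2]{GS10}.

\begin{construction}\label{con-chart}
Let $\tau'\in\sP'$ have a vertex $v$, and let $\tau\in\sP$ be the smallest cell containing $\tau'$. Let $U\subset X$ be the affine open set of $\tau'$. We define sets $I_1,\dots,I_q$ of two-cells and functions $w_1,\dots,w_q$ on $U$.
\begin{itemize}
\item If $\tau$ has dimension $0$ or $3$, then $q=0$.
\item If $\tau=\rho$, then $q=1$, $I_1=\{\rho\}$ and $w_1=f_{\rho,v}$.
\item If $\tau=\omega$, the $I_i$ are the branches and $w_i=f_i+\sum_\rho(f_{\rho,v}-f_{\rho,v}|_{X_\omega})$, summed over all legs.
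\end{itemize}
Then $w_i|_{X_\rho}=f_{\rho,v}$ for $\rho\in I_i$. By \eqref{eq-balance}, there is a convex function $\chi_i$ on the quotient fan of $\tau$ with kink one along $I_i$ and zero elsewhere. We pull back $\chi_i$, and the functions $\varphi_\tau$ and $\psi_{\tau'}$ on the quotient fans, to $\Lambda_v$. Let $M$ be the affine toric variety of the monoid
$$\{(m,\alpha,\beta,\gamma)\in\Lambda_v\oplus\ZZ\oplus\ZZ\oplus\ZZ^q\mid \alpha\ge\psi_{\tau'}(m),\ \beta\ge\varphi_\tau(m),\ \gamma_i\ge\chi_i(m)\}.$$
The last $2+q$ basis vectors give functions $r,t,W_1,\dots,W_q$. The divisor $t=0$ is $U\times\bA^q$. In particular $X$ is Cohen--Macaulay.

For $\rho\supset\tau$, set $u_\rho=1$ if $\rho$ lies in some $I_i$, and $u_\rho=f_{\rho,v}$ otherwise. Then $u_\rho=1$ on $X_\tau$. On an affine neighborhood $V$ of $X_\tau\cap U$ there are homomorphisms $h_\sigma\colon\Lambda_v\to\shO^\times(X_\sigma\cap V)$, equal to $1$ on $X_\tau$, with
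\begin{equation}\label{eq-h}
h_\sigma(m)=u_\rho^{\langle n_\rho,m\rangle}\,h_{\sigma^+}(m)\qquad\text{on }X_\rho\cap V.
\end{equation}
Indeed, by \eqref{eq-balance} the $n_\rho\otimes u_\rho$ form a cocycle in the complex $\prod_\sigma\to\prod_\rho\to\prod_\omega\to\cdots$ of such homomorphisms on the strata. The toric retractions onto faces split this complex into cellular cochain complexes of closed dual cells with constant coefficients. So it is exact in positive degrees.

Define $\phi\colon V\to U$ by $z^{(m,\alpha)}\mapsto h_\sigma(m)z^{(m,\alpha)}$ on $X_\sigma$. This map induces the identity on the normal cone of $X_\tau$, so it is \'etale after shrinking $V$. Lift the \'etale map $\phi\times\operatorname{id}\colon V\times\bA^q\to U\times\bA^q$ to the $t$-adic completion of $M$. In the lift, impose the equations $W_i=\tilde w_i$, where $\tilde w_i$ lifts $w_i$. The result is a flat formal deformation $\foV$ of $V$ over $R[[t]]$, which we call a {\bf chart}.

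If $\tau=\rho$, we take $h=1$ and $\tilde w_1=f_{\rho,v}$. For the chart around $\Gamma_p$ at a positive node, we take $v$ on the same side of the segments of slopes $b_1$ and $b_2$. Then $w_1-w_2$ is $r^{|a_p|}-1$ times a unit near $\Gamma_p$, and we require the same of $\tilde w_1-\tilde w_2$.
\end{construction}

The charts cover $X$, and each $\Gamma_p$ lies in a single chart. We give them the log structure induced by the divisor $rt=0$ of $M$.

\begin{lemma}\label{lem-local}
\begin{enumerate}
\item Away from $Z$, the charts are log smooth over $R[[t]]$. They induce one and the same log structure on $X\setminus Z$.
\item Near a generic point of $Z$, a chart is \'etale over $\{xy=t^kw\}\times\bA^1_R$.
\item For $c\neq0$, the restriction of a chart to $r=c$ is log toroidal in the sense of \cite{FFR}. Over $t\neq0$ its local models are smooth, except at points of $\Gamma$, where each fiber has one ordinary double point.
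\end{enumerate}
\end{lemma}
\begin{proof}
Consider a point of $V$. If $w_i$ does not vanish there, or if the point lies on no $X_\rho$ with $\rho\in I_i$, then locally $W_i$ is a coordinate on a smooth factor of $M$. The equation $W_i=\tilde w_i$ eliminates it. Away from $Z$ this applies to all $i$ and proves log smoothness.

The ghost sheaves are given by $\psi$ and $\varphi$, so they agree on overlaps. By \eqref{eq-h}, the log structure at the generic point of $X_\rho$ is that of \eqref{eq-slab}, which determines it up to unique isomorphism. At all other points of codimension at most one it is pulled back from the base. An isomorphism of log structures is a collection of isomorphisms of line bundles, so it extends across codimension two on the Cohen--Macaulay scheme $X$. This proves (1), compare \cite[Theorem~3.22]{GS06}.

At a point of $Z\setminus\Gamma$ with $r\neq0$, one index $i$ remains, and $w_i$ restricts to a fiber coordinate on the stratum. The equation $W_i=\tilde w_i$ eliminates this coordinate. So the chart is smooth over the toric variety of the monoid $\{\beta\ge\varphi(m),\ \gamma\ge\chi_i(m)\}$, with $m$ in the lattice transverse to the stratum. This gives (2). At a point of $\Gamma$ in a fiber $r=c$ there are two cases. For a positive node we have $W_1=W_2$ and obtain the same model with $\chi_1+\chi_2$ in place of $\chi_i$. For a negative node the chart is $xy=t^k(1+z_1)(1+z_2)$. Over $t\neq0$, the fibers of these models are the toric varieties of the cones over a unit segment or a standard triangle, or over a unit square at points of $\Gamma$. This proves (3).
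\end{proof}

\begin{definition}\label{def-type}
A flat formal deformation of an open subset of $X$, or of $X(c)$ with $c\neq0$, is {\bf admissible} if it is a log smooth deformation away from $Z$ and has the form $xy=t^kw$ of Lemma~\ref{lem-local} near the generic points of $Z$. A {\bf degeneration of type $\bB$} is a projective scheme over $\CC[[t]]$ whose completion is an admissible deformation of $X_0(\bB)=X(1)$, and is isomorphic near each node to a chart restricted to $r=1$. Here we use the trivial refinement.
\end{definition}

\section{Smoothing the family of central fibers}\label{sec-smoothing}
This section proves Theorem~\ref{thm-exist} and the following result.

\begin{theorem}\label{thm-family}
Let $\shX$ be a degeneration of type $\bB$ with geometric generic fiber $Y$, and let $s$ and $\bB'$ be as in Construction~\ref{con-refine}. There is a flat projective scheme $\shY$ over $R[[t]]$ with the following properties.
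\begin{enumerate}
\item $\shY|_{r=1}\cong\shX$. The induced first order deformation of $Y$ is non-trivial at the node $p$ if and only if $a_p\neq0$.
\item If all $a_p$ are non-zero, then $\shY|_{r=t}$ is a degeneration of type $\bB'$.
\end{enumerate}
\end{theorem}

We rely on the following theorem, whose proof builds on \cite{CLM,FFR}.

\begin{theorem}[Felten \cite{Fe}, see Definition~10.15 and Corollary~1.103]\label{thm-felten}
Let $X_0$ be a proper log toroidal family over the standard log point with trivial log canonical sheaf. Suppose that the members of an affine cover carry formal log toroidal deformations over $\CC[[t]]$ that are isomorphic on overlaps. Then the deformations of $X_0$ that are locally isomorphic to the given ones are unobstructed.
\end{theorem}

It is also shown in \cite{Fe} that the same holds for deformations of $X_0$ together with a line bundle.

Let $\Theta$ be the direct image to $X$ of the sheaf of log derivations of $X\setminus Z$ over $R$, and let $\Theta_c$ be the corresponding sheaf for $X(c)$. The next proposition lets us pass from the fibers to the family.

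\begin{proposition}\label{prop-theta}
\begin{enumerate}
\item If $F\subset X\setminus\Gamma$ is closed of codimension at least three, then $\shH^j_F(\Theta)=0$ for $j\le2$. The same holds on $X(c)$.
\item A class in $H^2(X,\Theta)$ is zero if its image in $H^2(X(c),\Theta_c)$ is zero for all $c\neq0$.
\item The map $H^1(X,\Theta)\to H^1(X(1),\Theta_1)$ is surjective.
\end{enumerate}
\end{proposition}

For the proof we use a complex of sheaves on the strata, in the spirit of \cite[\S3]{GS10} and \cite{Ru10}. Write $\shO_\tau=\shO_{X_\tau}$. Away from $Z$, the restriction of $\Theta$ to $X_\sigma$ is the sheaf $\shO_\sigma\otimes\check\Lambda_\sigma$ of relative log vector fields. Differentiating \eqref{eq-slab} shows that along $X_\rho$ the two trivializations are related by
\begin{equation}\label{eq-jump}
\xi_{\sigma^+}=\xi_\sigma\circ T_v+\xi_\sigma(\log f_{\rho,v})\,n_\rho .
\end{equation}
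For $\tau\subset\sigma$ we define a sheaf of rational sections of $\Theta|_{X_\tau\setminus Z}$ by
$$\shE_\tau=\shO_\tau\otimes\check\Lambda_\sigma+\sum_{\rho\supset\tau}\shO_\tau(Z_\rho)\,n_\rho .$$
By \eqref{eq-jump} it does not depend on $\sigma$. The sheaves $\shE^j=\bigoplus_{\operatorname{codim}\tau=j}\shE_\tau$ form a complex under restriction, with the signs of the dual cell decomposition.

\begin{lemma}\label{lem-complex}
We have $\shH^0(\shE^\bullet)=\Theta$, $\shH^1(\shE^\bullet)=\shO_\Gamma$, and $\shH^j(\shE^\bullet)=0$ for $j\ge2$. The same holds on $X(c)$ for the restricted complex.
\end{lemma}
\begin{proof}
The claim on $\shH^0$ holds because vector fields on $X_\sigma$ extend across the codimension two set $Z\cap X_\sigma$. The complex with terms $\bigoplus\shO_\tau$ resolves $\shO_X$, since each monomial contributes the cochain complex of a closed dual cell. Away from $Z$, the complex $\shE^\bullet$ is its tensor product with the vector bundle $\Theta$, which proves the lemma there.

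By \eqref{eq-jump}, the cokernel of $\shE_\sigma\oplus\shE_{\sigma^+}\to\shE_\rho$ is $\shO_\rho$ modulo $f_{\rho,v}$ and its logarithmic derivatives. This is $\shO_{\Gamma_p}$ if $\rho$ contains a negative node $p$, and zero otherwise. This settles the points that lie on no $X_\omega$.

Since $Z$ misses the $X_v$, it remains to work near a point of $X_\omega$ that lies on no smaller $X_\tau$. Let $J$ be the ideal of $X_\omega$. The cokernels just computed vanish here. A section of $J\shO_\rho$ extends to a function on $X$ that vanishes on the other two-cell strata. Hence $J\shE^0\to J\shE^1$ is surjective, while $J\shE^2=0$. In positive degrees we may therefore replace $\shE^\bullet$ by $\shE^\bullet/J\shE^\bullet$.

Let $C^\bullet$ be the cochain complex of the polygon dual to $\omega$. Taking the component tangent to $X_\omega$ maps $\shE^\bullet/J\shE^\bullet$ onto $\shO_\omega\otimes C^\bullet$. The kernel $\mathcal K^\bullet$ contains $\shO_\omega\otimes\Lambda_\omega^\perp\otimes C^\bullet$, which is exact in positive degrees. The quotient lives in degrees one and two. In degree one it consists of polar parts $g_\rho\in\shO_\omega(Z_\rho)/\shO_\omega$, one for each leg, and its differential is the surjection $(g_\rho)\mapsto\sum g_\rho n_\rho$. By \eqref{eq-balance}, the cocycles are the tuples that are constant on each branch. So $\shH^2(\mathcal K^\bullet)=0$ and
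$$\shH^1(\mathcal K^\bullet)=\bigoplus_i\shO_\omega/(f_i).$$
The $i$th summand is generated by the polar part of $\partial\log f_i$, where $\partial$ is the invariant vector field along $X_\omega$. By \eqref{eq-jump}, the connecting map from $\shO_\omega$ is the diagonal, up to sign. Its cokernel is zero if there is at most one branch. For two branches it is $\shO_\omega/(f_1,f_2)=\shO_{\Gamma_p}$. Each step applies equally to $X(c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-theta}]
Each $\shE_\tau$ is a sum of three line bundles of the form $\shO_\tau$ or $\shO_\tau(Z_\rho)$. So $\shE^j$ is Cohen--Macaulay with support of codimension $j$. Away from $\Gamma$ the complex resolves $\Theta$, and (1) follows.

These line bundles are nef on toric varieties that are projective over the base, so they have no higher cohomology. The only lattice points of $P_\rho$ are its vertices. Hence $H^0(\shE_\tau)=E_\tau\otimes R$, where $E_\tau$ is the complex vector space spanned by $\check\Lambda_\sigma$ and the sections
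\begin{equation}\label{eq-basis}
\frac{z^{\tilde m-\tilde m_v}}{f_{\rho,v}}\,n_\rho\qquad(\rho\supset\tau).
\end{equation}
By \eqref{eq-jump}, the $E_\tau$ are independent of $\sigma$ and form a complex $E^\bullet$. Lemma~\ref{lem-complex} gives an exact sequence
$$0\to H^1(X,\Theta)\to H^1(E^\bullet)\otimes R\xrightarrow{\ \mu\ }\bigoplus_p\shO(\Gamma_p)\to H^2(X,\Theta)\to H^2(E^\bullet)\otimes R.$$
There is a compatible sequence for $X(c)$, with $\mu$ replaced by $\mu\otimes R/(r-c)$.

The map $\mu$ is induced by a $\CC$-linear map $\mu_0\colon H^1(E^\bullet)\to\CC^N$. Indeed, at a negative node the numerators in \eqref{eq-basis} equal $\pm1$ on $\Gamma_p$. At a positive node, the polar parts of the fractions in \eqref{eq-basis} on $X_\omega$ are $0$ or $\pm1$ times that of $\partial\log f_i$. So $H^1(X(1),\Theta_1)=\ker\mu_0$ is contained in $\ker\mu$, which proves (3).

A class as in (2) maps to zero in the free module $H^2(E^\bullet)\otimes R$. So it lies in $\operatorname{coker}\mu$, and it vanishes in $\operatorname{coker}\mu\otimes R/(r-c)$ for all $c\neq0$. Let $Q=\operatorname{coker}\mu_0$, and let $Q_0\subset Q$ be spanned by the nodes with $a_p\neq0$. Then
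$$\operatorname{coker}\mu\cong\big(Q_0\otimes R/(r-1)\big)\oplus\big(Q/Q_0\otimes R\big),$$
so the class is zero.
\end{proof}

\begin{lemma}\label{lem-lift}
Let $V\subset X\setminus\Gamma$ be affine and open. Any isomorphism modulo $t^j$, $j\ge1$, between two admissible deformations of $V$ extends to all orders. In particular, the two deformations are isomorphic. The same holds on $X(c)$ for $c\neq0$.
\end{lemma}
\begin{proof}
We first work near a generic point of $Z$. The two deformations have coordinates $x,y,w,u$ and $x',y',w',u'$ with $xy=t^kw$ and $x'y'=t^kw'$. Their log structures agree on $V$. After multiplying by units we may thus assume that $x'=x$, $y'=y$ and $w'=w+\alpha x+\beta y$ on $V$. The identity
$$(x+t^k\beta)(y+t^k\alpha)=t^k(w+\alpha x+\beta y+t^k\alpha\beta)$$
lifts the primed coordinates to the first deformation and gives an isomorphism. Moreover, $\Theta$ is generated here by the reductions of
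$$x\partial_x-y\partial_y,\quad x\partial_x+w\partial_w,\quad y\partial_w+t^k\partial_x,\quad x\partial_w+t^k\partial_y,\quad\partial_u.$$
These derivations are defined to all orders. By induction on the order, every infinitesimal automorphism is a product of exponentials of their multiples, so it extends. This proves the lemma near the generic points of $Z$.

Away from $Z$, isomorphisms extend locally by log smoothness. So the extensions to the next order form a $\Theta$-torsor on $V\setminus F$, for a closed set $F$ of codimension at least three. By Proposition~\ref{prop-theta}(1) we have $H^1(V\setminus F,\Theta)=0$. Hence there is an extension on $V\setminus F$, and it extends over $F$ because $V$ is Cohen--Macaulay.
\end{proof}

Fix a finite affine cover of $X$ by restrictions of charts such that each $\Gamma_p$ meets only one member. By Lemma~\ref{lem-lift}, the charts are isomorphic on overlaps. The transformations \eqref{eq-jump} have determinant one and $B$ is oriented, so the log canonical sheaf is trivial. By Lemma~\ref{lem-local}, Theorem~\ref{thm-felten} applies to every $X(c)$ with $c\neq0$. The resolution of $\shO_X$ used above also gives
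\begin{equation}\label{eq-HO}
H^j(X,\shO_X)=H^j(B,\CC)\otimes R,\qquad H^j(X(c),\shO)=H^j(B,\CC).
\end{equation}
In particular, ample line bundles lift to all formal deformations. By Grothendieck's existence theorem, these deformations are completions of projective schemes.

\begin{proof}[Proof of Theorem~\ref{thm-exist}]
Theorem~\ref{thm-felten} for $X(1)$ gives a degeneration of type $\bB$. By Lemma~\ref{lem-lift}, any degeneration of this type is glued from charts. So its complete local rings along $t=0$ are those of the models in Lemma~\ref{lem-local}(3), and they determine the singularities of the generic fiber $Y$. By \eqref{eq-HO} and semicontinuity, $h^1(\shO_Y)=h^2(\shO_Y)=0$. The dualizing sheaf of $X(1)$ is its log canonical sheaf \cite[\S2]{FFR}. It is trivial, and it stays trivial in the family because $H^1(X(1),\shO)=0$.
\end{proof}

\begin{proposition}\label{prop-b1}
If a tropical conifold has a node, then $B$ is a rational homology sphere.
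\end{proposition}
\begin{proof}
For the trivial refinement, we have used this hypothesis only in the consequences drawn from \eqref{eq-HO}. Without it, the version of Theorem~\ref{thm-felten} with a line bundle still gives a projective nodal threefold $Y$. By \cite[Theorem~1.10]{FFR}, the log Hodge groups are free and commute with base change. So $Y$ has trivial canonical sheaf and $h^1(\shO_Y)=b_1(B)$. By \cite[Theorem~8.3]{Ka85}, the Albanese map of $Y$ is an \'etale locally trivial fiber bundle over an abelian variety of this dimension. As $Y$ has an isolated singular point, the dimension is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-family}]
We choose the charts at $\Gamma$ so that for $r=1$ they restrict to the given charts of $\shX$. This is possible because two solutions of \eqref{eq-h} differ by a homomorphism to $\shO^\times$, and such homomorphisms and the lifts $\tilde w_i$ extend from $r=1$.

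Suppose we have glued the charts modulo $t^j$, with an isomorphism of the fiber $r=1$ to $\shX$ modulo $t^j$. The overlaps miss $\Gamma$, so the gluing maps lift by Lemma~\ref{lem-lift}. Their failure to satisfy the cocycle condition modulo $t^{j+1}$ is a class in $H^2(X,\Theta)$. Its image in $H^2(X(c),\Theta_c)$ is the obstruction to lifting the fiber $r=c$, and for $c\neq0$ it vanishes by Theorem~\ref{thm-felten}. By Proposition~\ref{prop-theta}(2) the class is zero, so we can glue modulo $t^{j+1}$.

Infinitesimal automorphisms of log toroidal deformations lift locally, because the log derivations commute with base change \cite[Theorem~8.63]{Fe}. So the new fiber $r=1$ differs from $\shX$ by a class in $H^1(X(1),\Theta_1)$. We remove this class by Proposition~\ref{prop-theta}(3). By induction and algebraization we obtain $\shY$.

Over $t\neq0$, the chart at a node has the form $x_1y_1-x_2y_2=(r^{|a_p|}-1)\cdot\text{unit}$. For a negative node this is read off from the slab function. For a positive node it is the equation $W_1-W_2=\tilde w_1-\tilde w_2$, with $W_i=x_iy_i$. This proves (1).

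The restriction to $r=t$ has central fiber $X_0(\bB')$. It is log smooth away from $Z$, with ghost sheaf given by $\psi+\varphi$. Along the open stratum of a two-cell $\rho'\subset\rho$ it has the form $xy=t^kf_{\rho,v}$. On this stratum only the monomials of $P_{\rho'}$ survive, so $f_{\rho,v}$ restricts to the slab function of $\bB'$. Along the other two-cells it has the form $xy=t^k$. As in Lemma~\ref{lem-local}, the log structure is therefore that of $\bB'$, and the deformation is admissible. This proves (2).
\end{proof}

\section{Small resolutions of the mirror}\label{sec-resolution}
On the mirror side, the same subdivision acts as a birational modification. Dilating $B$ multiplies the polarization of $\check\bB$, which amounts to a base change $t\mapsto t^L$. We perform this base change without further mention.

\begin{theorem}\label{thm-resolve}
Let $\check\shX$ be a degeneration of type $\check\bB$, and let $s$ and $\bB'$ be as in Construction~\ref{con-refine}. There is a projective morphism $\check\shX'\to\check\shX$ such that the completion of $\check\shX'$ is an admissible deformation of $X_0(\check\bB')$. On generic fibers it is a small resolution of the nodes with $a_p\neq0$ and an isomorphism elsewhere. The sign of $a_p$ determines which of the two small resolutions of $p$ occurs.
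\end{theorem}

We first restate the charts in dual terms. Write $\check X=X_0(\check\bB)$ and $\check X'=X_0(\check\bB')$. The stratum $\check X_\tau$ dual to $\tau\in\sP$ is the toric variety of the quotient fan of $\tau$. The subdivision gives a morphism $\pi\colon\check X'\to\check X$. Locally it is the restriction to $t=0$ of a toric modification, so $\pi_*\shO_{\check X'}=\shO_{\check X}$.

Slab functions are now indexed by edges, and we normalize them at a three-cell $\sigma$. The function $f_\omega$ is a product of factors $f_{\omega,i}$, one for each branch. On $\check X_\rho$ the factor $f_{\omega,i}$ restricts to $1+z^{n_\rho}$ if $\rho\in I_i$, and to $1$ otherwise. Write $|P|$ for the lattice length of a segment or point $P$. By the list in Construction~\ref{con-refine}, the slab function $f_{\omega'}$ of $\check X'$ is the pullback of
\begin{itemize}
\item the product of those $f_{\omega,i}$ for which $b_i$ is the slope on $\omega'$, if $\omega'\subset\omega$,
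\item $(1+z^{n_\rho})^{|P_{\omega'}|}$, if $\omega'\subset\rho$ meets the interior of $\rho$,
\item $1$ in all other cases.
\end{itemize}

Consider the chart dual to $\tau\subset\sigma$. Up to the sign $-1$ on $\Lambda_\sigma$, its model $M$ is the toric variety of the cone over the Cayley polytope
$$\Cay(\tau,P_1,\dots,P_q)=\conv\big(\tau\times e_0,\,P_1\times e_1,\dots,P_q\times e_q\big),$$
where $P_i$ has support function $\chi_i$. At the nodes we regroup the summands as in the proof of Lemma~\ref{lem-local}, which does not change the chart. Then $q=0$ if $\tau$ has dimension $0$ or $3$. For $\tau=\rho$ we have $q=1$ and $P_1=P_\rho$, with $w_1=1$ if $P_\rho$ is a point. For $\tau=\omega$ we have $P_i=[0,d_\omega]$ and $w_i=f_{\omega,i}$ for each branch. Equation \eqref{eq-h} reads
\begin{equation}\label{eq-hdual}
h_v=(d_\omega\otimes u_\omega)\,h_{\bar v}\quad\text{on }\check X_\omega\cap V,\qquad h_v\in\Lambda_\sigma\otimes\shO^\times(\check X_v\cap V),
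\end{equation}
for the edges $\omega=[v,\bar v]$ of $\tau$.

Each $P_i$ carries heights, namely $\lambda_e$ if $\tau=\rho$, and $0,b_i(e)$ if $\tau=\omega$. Together with $\psi_e$ on $\tau$, they induce a regular subdivision of the Cayley polytope. Let $M'\to M$ be the corresponding toric modification and set $\foV'=\foV\times_MM'$.

\begin{lemma}\label{lem-modified}
The formal scheme $\foV'$ is an admissible deformation of $\pi^{-1}V\subset\check X'$, and $\foV'\to\foV$ restricts to $\pi$.
\end{lemma}
\begin{proof}
By \eqref{eq-summand} and the choice of slopes on edges, the subdivision consists of polytopes $\Cay(\tau',P_{1,\tau'},\dots,P_{q,\tau'})$ and their faces. Here $\tau'\in\sP'$ runs over the cells in $\tau$, and $P_{i,\tau'}$ is a Minkowski summand of a dilate of $\tau'$. So $M'$ is covered by toric varieties of the same shape as $M$. On the component of a vertex $v'$, the monomial of $n\in\check\Lambda_\sigma$ has exponents $\langle n,v'\rangle$ and $\langle n,P_{i,v'}\rangle$, whichever cell $\tau'\ni v'$ we use. Hence the divisor $t=0$ of $M'$ is $\pi^{-1}U\times\bA^q$, and it maps to $U\times\bA^q$ by $\pi\times\operatorname{id}$. It follows that $\foV'$ is flat with central fiber $V\times_{\phi,U}\pi^{-1}U$.

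For a cell of $\sP'$, call the smallest cell of $\sP$ containing it its \emph{carrier}. For an edge $\omega'\subset\tau$ set
$$u_{\omega'}=f_{\omega'}\prod_iw_i^{-|P_{i,\omega'}|}.$$
By the list of slab functions, the factors that vanish somewhere on $\check X_\tau$ cancel. So after shrinking $V$, this is a unit on the stratum of the carrier of $\omega'$. The product of the $u_{\omega'}$ over $\omega'\subset\omega$ is $u_\omega$. The product of the $d_{\omega'}\otimes u_{\omega'}$ around a two-cell $\rho'$ is trivial on the stratum of its carrier. Indeed, if the carrier is a two-cell, the edges of $P_{\rho'}$ and of $P_{i,\rho'}$ close up. If it is a three-cell, all $u_{\omega'}$ restrict to $1$.

So for each vertex $v'\in\tau$ with carrier $\tau_1$, we can define $h_{v'}\in\Lambda_\sigma\otimes\shO^\times(\check X_{\tau_1}\cap V)$ as follows. Start from $h_v$ at a vertex of $\tau_1$ and impose \eqref{eq-hdual}, with the $u_{\omega'}$, along any edge path to $v'$ in $\tau_1$. Translation by $h_{v'}$ on the component of $v'$ covers $\phi$, because $h_{v'}\equiv h_v$ modulo $\Lambda_{\tau_1}$. These translations agree on double strata and give an isomorphism $\pi^{-1}V\to V\times_{\phi,U}\pi^{-1}U$.

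With this identification, $\foV'$ is obtained from the $h_{v'}$ and $w_i$ exactly as in Construction~\ref{con-chart}. Its slab functions are $u_{\omega'}\prod w_i^{|P_{i,\omega'}|}=f_{\omega'}$. The proof of Lemma~\ref{lem-local} shows that it is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-resolve}]
Let $\check Z\subset\check X$ be the zero locus of the slab functions. By Lemma~\ref{lem-lift}, the completion of $\check\shX$ is glued from charts. At all but finitely many points of $\check Z$ it has the form $xy=t^kw$. We choose the cover so that the overlaps miss the exceptional points.

We claim that the gluing maps lift to the $\foV'$. Away from $\check Z$, the map $\foV'\to\foV$ is the log modification given by $\sP'$, which is intrinsic. A point of $\check Z$ in an overlap lies in the open stratum of an edge $\omega$ of length $k$ and belongs to one branch $I_i$. This singles out the segment $\omega'\subset\omega$ of slope $b_i$. Near the point, $\foV'$ is the blowup of a product of ideals, one for each division point $j$ of $\omega=[0,k]$. The ideal is $(x,t^j)$ on one side of $\omega'$ and $(y,t^{k-j})$ on the other. These are symbolic powers of the ideals of the two components of $t=0$, so they are intrinsic too. The claim follows. The lifts are unique and so satisfy the cocycle condition.

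Next we check that the lifts are the identity on $\check X'$. It suffices to do so over the complement of $\check Z$, which is dense in $\check X'$. There, each chart identifies $\check X'$ with the log modification and thereby makes $\pi$ a log morphism over the log point. Two such enhancements of $\pi$ differ by a homomorphism from the relative ghost sheaf of $\check X$ to $\pi_*\shO^\times_{\check X'}=\shO^\times_{\check X}$. It is trivial, because the source vanishes at the generic points of the reduced scheme $\check X$. A log modification is a monomorphism of fine saturated log schemes, so the identifications agree.

We have obtained an admissible deformation of $\check X'$ with a map to the completion of $\check\shX$. Both the deformation and the map algebraize, by \eqref{eq-HO} for $\check\bB'$. Over $t\neq0$, the map $M'\to M$ is given by the induced subdivision of $\Cay(P_1,\dots,P_q)$. This polytope is a simplex, except at a node, where it is a unit square. The alternating sum of the heights at its corners is $\pm a_p$, with a fixed sign. So the square is undivided if $a_p=0$, and otherwise it is cut along the diagonal determined by the sign of $a_p$. Passing to the complete local rings of $\check\shX$ gives the statement on generic fibers.
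\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}
We identify the algebraic closure of $\CC((t))$ with $\CC$. The local class group of an ordinary double point is $\ZZ$, and its two generators correspond to the two small resolutions. For a nodal Calabi--Yau threefold $Y$, let $\sfC(Y)\subset\QQ^N$ be the span of the local classes of all Weil divisors. We recall two facts.
\begin{enumerate}
\item[(a)] A small resolution of some of the nodes is projective if and only if $\sfC(Y)$ contains a vector that has the corresponding signs at these nodes and vanishes at the others.
\item[(b)] As $h^2(\shO_Y)=0$, the space $\sfC(Y)^\perp$ is the space of relations among the exceptional curves of an analytic small resolution. By Friedman \cite{Fr}, its complexification is the image of the first order deformations of $Y$ in those of the nodes, up to rescaling coordinates. The deformation space of $Y$ is smooth, and $Y$ is smoothable if and only if $\sfC(Y)^\perp$ contains a vector without zero entries \cite{Fr,Ka92,Ti}.
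\end{enumerate}
We choose the generators for $\check Y$ to match the signs in Theorem~\ref{thm-resolve}. By the \emph{supports} and \emph{sign vectors} of a subspace of $\QQ^N$ we mean those of its elements.

\begin{proposition}\label{prop-signs}
The spaces $\sfS$ and $\sfC(\check Y)$ have the same sign vectors. The spaces $\sfS$ and $\sfC(Y)^\perp$ have the same supports.
\end{proposition}

We need a standard fact on matroid quotients and include the argument.

\begin{lemma}\label{lem-matroid}
Let $A,A'\subset\QQ^N$ be subspaces such that every support of $A$ is a support of $A'$. Then $\dim A\le\dim A'$. In case of equality, they have the same supports.
\end{lemma}
\begin{proof}
For $J\subset N$, let $A_J$ and $A'_J$ be the subspaces of vectors that vanish on $J$. They satisfy the hypothesis again. If adding a point to $J$ lowers $\dim A_J$, it also lowers $\dim A'_J$. This gives $\dim A_J\le\dim A'_J$ for all $J$. If equality holds for $J$, this inequality shows that it persists when a point is added. So equality for $J=\emptyset$ implies equality for all $J$. The function $J\mapsto\dim A_J$ determines the supports.
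\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-signs}]
By Theorem~\ref{thm-resolve} and (a), every sign vector of $\sfS$ is one of $\sfC(\check Y)$. By Theorem~\ref{thm-family} for $\check\bB$ and (b), every support of $\check\sfS$ is one of $\sfC(\check Y)^\perp$. Lemma~\ref{lem-matroid} gives
$$\dim\sfS\le\dim\sfC(\check Y),\qquad\dim\check\sfS\le|N|-\dim\sfC(\check Y).$$
By Proposition~\ref{prop-dual}, both are equalities. So in both cases the supports agree. Exchanging $\bB$ and $\check\bB$ gives the second assertion.

A non-zero vector of minimal support in a subspace is determined by its support up to a scalar. So the sign vector of any such element of $\sfC(\check Y)$ is a sign vector of $\sfS$. Every element of $\sfC(\check Y)$ is a sum of elements of minimal support whose signs do not conflict. The sum of the corresponding elements of $\sfS$ has the same sign vector. This proves the first assertion.
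\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-equiv}]
Condition (1) says that $\sfS$ contains a vector without zero entries. It is equivalent to (2) by Proposition~\ref{prop-vanishing} and to (3) by Theorem~\ref{thm-tropical}. It is equivalent to (4) and to (5) by Proposition~\ref{prop-signs}, together with (b) and (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By (a) and Proposition~\ref{prop-signs}, there is a class $s$ whose weights are all non-zero and have the signs of the resolution $\check Y'$. Let $\bB'$ be the tropical smoothing that Construction~\ref{con-refine} builds from $s$. A small resolution is determined by its choices at the nodes. So $\check Y'$ is the geometric generic fiber of the family $\check\shX'$ of Theorem~\ref{thm-resolve}, which is a degeneration of type $\check\bB'$.

By Theorem~\ref{thm-family}, the threefold $Y$ and a smooth threefold $Y'$ of type $\bB'$ are geometric fibers of one flat projective family over the integral domain $R[[t]]$. They therefore lie on a common irreducible component of a Hilbert scheme. Hence $Y$ has a smoothing that is deformation equivalent to $Y'$. The deformation space of $Y$ is smooth, so any two smoothings of $Y$ are deformation equivalent.
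\end{proof}

\end{document}
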